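\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\cle}{\mathcal{E}}
\newcommand{\clk}{\mathcal{K}}
\newcommand{\cls}{\mathcal{S}}
\newcommand{\mfh}{\mathfrak{H}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

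\title{The Fourth-Moment Theorem in Total Variation\\ and a Feldman--H\'ajek Theorem for Wiener Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $F$ be a centered random element of a separable Hilbert space with a finite Wiener--It\^o chaos expansion, and let $Z$ be the Gaussian element with the same covariance. We determine their total variation distance. If the normalized contractions of $F$ tend to zero in some Schatten norm of finite index, then
\[
\dtv(F,Z)=2\Phi(\clk/2)-1+o(1),\qquad \clk^2=\sum_{j=3}^m\frac{\|\kappa_j\|^2}{j!}.
\]
Here $\kappa_j$ are the cumulant tensors of $F$, measured in the Cameron--Martin norm of $Z$. Neither $m$ nor the error bound depends on the dimension or the covariance, and we also prove non-asymptotic upper and lower bounds. In a fixed chaos, a bound on one fourth-order contraction reduces the formula to the third and fourth cumulants. This extends the optimal Fourth-Moment Theorem of Nourdin and Peccati to infinite dimensions. We then prove a Feldman--H\'ajek theorem: if the contractions belong to a Schatten class and the Malliavin matrix is injective, the law of $F$ is absolutely continuous with respect to that of $Z$ when $\clk<\infty$, and singular otherwise. The results apply in regimes where the fourth-moment excess diverges. They give sharp thresholds for Breuer--Major processes, and cover nonlinear shifts of Gaussian fields beyond the Cameron--Martin space.
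\end{abstract}

\section{Introduction}

Let $\{F_n\}$ be real-valued multiple Wiener--It\^o integrals of fixed order and unit variance. Nualart and Peccati \cite{NuaPec} proved that $F_n$ converges in law to a standard normal variable $N$ exactly when the fourth cumulant $\kappa_4(F_n)$ tends to zero. Nourdin and Peccati \cite{NouPecOpt} then found the order of the error,
\begin{equation}\label{eq:NP}
\dtv(F_n,N)\asymp|\kappa_3(F_n)|+\kappa_4(F_n).
\end{equation}

Bourguin and Campese \cite{BouCam} began the study of this phenomenon in a Hilbert space $\clh$. It was later observed in \cite{BBCP} that their distance does not metrize weak convergence. D\"uker and Zoubouloglou \cite{DukZou} obtained a valid theorem: if the covariance operators converge in trace norm, then coordinatewise convergence of fourth moments is equivalent to convergence in law. Their quantitative results are upper bounds for a smooth distance, based on the trace norm of the Malliavin--Stein operator.

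We look for the counterpart of \eqref{eq:NP}, that is, for the actual size of $\dtv(F,Z)$ when $Z$ is Gaussian with the covariance of $F$. Normalizing the principal components of $F$ gives a finite or infinite orthonormal family $Y=(Y_i)$, to be compared with independent standard normal variables $G=(G_i)$. In a fixed chaos, the standard multivariate bounds \cite{NouRos,NPS,LNP} are governed by the excess $\EE\|Y\|^4-\EE\|G\|^4$. The next example, a special case of Proposition \ref{prop:BM}, shows that this quantity does not determine the answer.

\begin{example}\label{ex:intro}
Let $Y_i=(p!\,\ell)^{-1/2}\sum_{k=1}^{\ell}H_p(g_{i,k})$, $1\le i\le d$, where the $g_{i,k}$ are independent standard normal variables and $\ell\to\infty$. The excess is of order $d/\ell$, and the tensor of fourth cumulants has Euclidean norm of order $\sqrt d/\ell$. For $p=3$, we have $\dtv(Y,G)\to0$ exactly when $d=o(\ell^2)$, so the excess may diverge. For $p=2$, convergence requires $d=o(\ell)$, so a vanishing fourth cumulant tensor is not enough.
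\end{example}

Our first main result, Theorem \ref{thm:main}, concerns an arbitrary finite chaos expansion. We view the contractions of $Y$ as operators, and let $\eta_q$ be the $2q$-th power of their largest Schatten $2q$-norm. In a fixed chaos, $\eta_2$ is comparable to the excess, and the condition $\eta_q\to0$ becomes weaker as $q$ grows. We prove that, if it holds for \emph{some} finite $q$, then
\begin{equation}\label{eq:formula}
\dtv(F,Z)=2\Phi(\clk/2)-1+o(1),\qquad \clk^2=\sum_{j=3}^m\frac{\|\kappa_j\|^2}{j!}.
\end{equation}
Here $\Phi$ is the normal distribution function, $\kappa_j$ is the tensor of joint cumulants of $Y$, and $m$ depends only on $q$ and the chaos order. We also show that $\dtv(F,Z)$ is comparable to $\min\{1,\clk\}$ up to an additive error $O(\eta_q)$, with dimension-free constants. In a fixed chaos, the cumulants of order five and higher are controlled by a single fourth-order contraction. This gives the Fourth-Moment Theorem in total variation, Theorem \ref{thm:FMT}.

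Our second main result concerns one fixed random variable. By the theorem of Feldman and H\'ajek \cite{Fel,Haj}, two centered Gaussian measures are equivalent or singular, according to a Hilbert--Schmidt condition on their covariances. Theorem \ref{thm:FH} gives such an alternative for Wiener chaos. If $\eta_q<\infty$ for some $q$ and the Malliavin matrix is injective, then the law of $F$ is absolutely continuous with respect to that of $Z$ when $\kappa_3,\dots,\kappa_m$ are square summable, and singular otherwise. Unlike Kakutani's theorem \cite{Kak}, it needs no independence. Unlike Ramer's theorem \cite{Ram}, it does not require $F$ to be a Cameron--Martin perturbation of a Gaussian element.

The closest earlier results are of two kinds. In fixed dimension, \eqref{eq:NP} has been extended to vectors by Chen, Chen and Liu \cite{CCL}, and scalar Edgeworth expansions in total variation were obtained in \cite{MPS,Man}. In growing dimension, sharp thresholds are known for particular models: Wishart matrices \cite{BDER,JiaLi}, many masked Wishart matrices \cite{BBH} and, recently, Wishart tensors \cite{DeKun}. R\'acz and Richey \cite{RacRic} computed the limiting distance for Wishart matrices from the explicit density. Formula \eqref{eq:formula} shows that the profile they found is universal among Gaussian polynomials with small contractions. Its proof also shows that polynomials of bounded degree give asymptotically optimal tests in this class; see \cite{HKKLMT} for other rigorous consequences of low-degree bounds.

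We use several known tools: cumulant expansions along a Gaussian interpolation \cite{Bar,NouPecCum,BBNP}, localized integration by parts \cite{BalCar}, iterated noncommutative Khintchine inequalities \cite{HaaPis,BLNH}, and bounds on graph sums obtained by ordering the vertices \cite{MinSpe}. The difficulty is that the remainder of a short expansion can have a huge norm, while higher derivatives of a bounded test function are not controlled at all. We address it in three steps. Every large connected diagram contains a long geodesic, along which H\"older's inequality converts weak Schatten bounds into a Hilbert--Schmidt bound (Lemma \ref{lem:diagrams}). Derivatives can be removed from the test function at a dimension-free cost (Lemma \ref{lem:IBP}). Finally, the interpolating densities nearly solve a linear differential equation in time, which can be integrated pointwise.

Section \ref{sec:appl} contains three applications. We find the resolution at which a Breuer--Major process stops being Gaussian in total variation. We treat two shifts of a Gaussian field by a Wick cube, one singular and one absolutely continuous. Lastly, a spiked tensor shows that \eqref{eq:formula} is false without an assumption on contractions.

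\section{Preliminaries}

Sections \ref{sec:notation} and \ref{sec:malliavin} fix notation and list the standard facts that we use. Section \ref{sec:quantities} defines the quantities in the main theorems, and Section \ref{sec:diagrams} sets up the diagram estimates.

\subsection{Notations}\label{sec:notation}

Throughout, $p\ge2$ and $q\ge1$ are integers and $m\doteq p^{2q+1}$. Unless stated otherwise, the positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $p$ and $q$. Further dependence is shown by subscripts. We put
\[
\dtv(X,X')\doteq\sup_A|\PP(X\in A)-\PP(X'\in A)|,\qquad \Psi(x)\doteq2\Phi(x/2)-1,\qquad\Psi(\infty)\doteq1.
\]
Hilbert spaces are real and separable. We write $\|\cdot\|$ for the Hilbert norm of a vector or tensor, $\|\cdot\|_{\op}$ and $\|\cdot\|_{\cls_s}$ for the operator and Schatten norms, and $\|\cdot\|_s$ for the norm of $L^s(\Omega)$. The Hermite tensors on $\RR^d$ are $H_j(x)\doteq\EE(x+\mathrm iG)^{\otimes j}$, where $G$ is a standard normal vector.

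A \emph{flattening} of a tensor is the operator obtained by declaring each factor an input or an output. Its operator norm is at most the norm of the tensor, with equality if there are no inputs or no outputs. We write $\|K\|_*$ for the largest operator norm of a flattening of $K$ that has both an input and an output.

The noncommutative Khintchine inequality \cite{LusPis} states that, for $2\le s<\infty$, operators $B_\alpha$ and independent standard normal variables $g_\alpha$,
\begin{equation}\label{eq:NCK}
\Big(\EE\Big\|\sum_\alpha g_\alpha B_\alpha\Big\|_{\cls_s}^s\Big)^{1/s}
\le C_s\max\Big\{\Big\|\Big(\sum_\alpha B_\alpha^*B_\alpha\Big)^{1/2}\Big\|_{\cls_s},\Big\|\Big(\sum_\alpha B_\alpha B_\alpha^*\Big)^{1/2}\Big\|_{\cls_s}\Big\}.
\end{equation}
The two norms on the right are those of the flattenings of $(B_\alpha)_\alpha$ in which $\alpha$ is an output and an input, respectively.

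\subsection{Malliavin calculus}\label{sec:malliavin}

We work with an isonormal Gaussian process over $\mfh$. The symbols $I_k$, $D$, $\delta$, $L^{-1}$ and $\otimes_r$ denote multiple integrals, the Malliavin derivative, the divergence, the pseudo-inverse of the Ornstein--Uhlenbeck generator and contractions \cite{NouPecBook,Nua}. Kernels are symmetrized when $I_k$ is applied. The Wick product is defined by $I_k(f)\diamond I_l(g)\doteq I_{k+l}(f\otimes g)$.

A \emph{polynomial of degree at most $n$} is a Hilbert space-valued random variable in the sum of the chaoses of order at most $n$. On such polynomials, all norms $\|\cdot\|_s$ with $1\le s<\infty$ and all Malliavin--Sobolev norms $\|\cdot\|_{a,s}$ are equivalent. Meyer's inequality gives
\begin{equation}\label{eq:Meyer}
\|\delta(v)\|_{a,s}\le C_{a,s}\|v\|_{a+1,s},\qquad1<s<\infty.
\end{equation}
In both statements the constants do not depend on the Hilbert spaces involved. The divergence is local: if $v$ is Malliavin differentiable and vanishes on an event, so does $\delta(v)$. See Sections 1.3--1.5 of \cite{Nua} for these facts. We also use the covariance identity
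\begin{equation}\label{eq:cov}
\EE\la A,U-\EE U\ra=\EE\la DA,-DL^{-1}U\ra.
\end{equation}

\subsection{Cumulants and contraction operators}\label{sec:quantities}

Let $F\ne0$ be a centered $\clh$-valued polynomial of degree at most $p$. Write its covariance operator as $\sum_{i\in J}\lambda_ie_i\otimes e_i$, with $\lambda_i>0$ and orthonormal $e_i$, where $J=\{1,\dots,d\}$ or $J=\NN$. Let $Z$ be the centered Gaussian element with this covariance, and set $\cle\doteq\ell^2(J)$. Define
\[
Y_i\doteq\frac{\la F,e_i\ra}{\sqrt{\lambda_i}}=\sum_{k=1}^pY_i^{k},\qquad Y_i^k=\frac{I_k(f_{k,i})}{\sqrt{k!}},\qquad f_{k,i}\in\mfh^{\odot k}.
\]
We call a centered orthonormal family of polynomials of degree at most $p$ \emph{isotropic}. The family $Y$ is isotropic, and every isotropic family arises in this way. If $G=(G_i)_{i\in J}$ has independent standard normal entries, then $\dtv(F,Z)=\dtv(Y,G)$.

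Let $\kappa_j\doteq(\kappa(Y_{i_1},\dots,Y_{i_j}))_{i_1,\dots,i_j\in J}$ be the array of joint cumulants, and let $\|\kappa_j\|\in[0,\infty]$ be its $\ell^2$ norm. Put
\[
\clk=\clk(F)\doteq\Big(\sum_{j=3}^m\frac{\|\kappa_j\|^2}{j!}\Big)^{1/2}.
\]
For $1\le r\le k\le p$, the \emph{contraction operators} are
\begin{align*}
V_{k,r}&:\mfh^{\otimes r}\to\cle\otimes\mfh^{\otimes(k-r)},& V_{k,r}u&\doteq(f_{k,i}\otimes_ru)_{i\in J},\\
W_{k,r}&:\cle\to\cle\otimes\mfh^{\otimes(k-r)},& W_{k,r}a&\doteq\Big(\sum_{i'}a_{i'}f_{k,i'}\otimes_rf_{r,i}\Big)_{i\in J}.
\end{align*}
Isotropy means that $\sum_kV_{k,k}V_{k,k}^*=\Id$, so $\|V_{k,k}\|_{\op}\le1$. Giving unbounded operators infinite norm, we define
\[
\theta\doteq\max_{1\le r<k\le p}\max\big\{\|V_{k,r}\|_{\cls_{2q}},\|W_{k,r}\|_{\cls_{2q}}\big\},\qquad \eta=\eta_q(F)\doteq\theta^{2q}.
\]
We also write $\clk(Y)$ and $\eta_q(Y)$. If $F$ lies in the $p$-th chaos, we abbreviate $f_i=f_{p,i}$. Then $W_{k,r}=0$ for $r<k$, and $\eta_2=\max_{r<p}\sum_{i,i'}\|f_i\otimes_rf_{i'}\|^2$. For finite $J$ this is comparable to $\EE\|Y\|^4-\EE\|G\|^4$; see \cite{NouRos}.

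\begin{remark}\label{rem:Riesz}
Let $S=(S_i)$ be a centered family of polynomials whose covariance matrix $\Sigma$ is bounded and invertible on $\cle$. Then $Y=\Sigma^{-1/2}S$ is isotropic. Its cumulants and contraction operators are those of $S$, with $\Sigma^{-1/2}$ applied to each factor $\cle$, so their norms change by bounded factors. The series defining this change of variables and its inverse converge in $L^2$ under every centered law with the given covariance. Hence the change preserves the distance to the Gaussian law, as well as absolute continuity and singularity.
\end{remark}

\subsection{Diagrams}\label{sec:diagrams}

Suppose that $J$ is finite. A \emph{vertex of order $k$} carries the tensor $(f_{k,i})_i\in\cle\otimes\mfh^{\otimes k}$. We call the factor $\cle$ its \emph{index}, and the $k$ factors $\mfh$ its \emph{legs}. A \emph{diagram} $\mfg$ consists of $j$ labelled vertices and a partial matching of their legs, in which no two legs of the same vertex are matched. Matched pairs are \emph{edges}, and the other legs are \emph{free}. A diagram without free legs is \emph{closed}.

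Contracting along the edges gives a tensor $t_\mfg\in\cle^{\otimes j}\otimes\mfh^{\otimes n}$, where $n$ is the number of free legs. Put $I(\mfg)\doteq\prod_v(k_v!)^{-1/2}I_n(t_\mfg)$, where $k_v$ is the order of $v$. The product and diagram formulas \cite{Jan} read
\begin{equation}\label{eq:diagram}
Y^{\otimes j}=\sum_{\mfg}I(\mfg),\qquad\kappa_j=\sum_{\mfg\text{ closed, connected}}I(\mfg).
\end{equation}

We estimate diagrams by the following \emph{ordering bound}, which applies to any finite network of tensors. Fix a flattening of $t_\mfg$ and a linear order of the vertices. Direct each edge from its earlier to its later endpoint, and regard inputs as incoming and outputs as outgoing. Let $T_v$ be the flattening of the tensor at $v$ from its incoming to its outgoing factors. The flattening of $t_\mfg$ is the composition of the operators $T_v\otimes\Id$. Its operator norm is therefore at most the product of the \emph{costs} $\|T_v\|_{\op}$.

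Call a vertex of order $k$ \emph{admissible} if its index is an output and it has $r\ge1$ incoming legs, or its index is an input and it has $r\ge1$ outgoing legs. Then $T_v$ is $V_{k,r}$ or $V_{k,r}^*$. Thus an admissible vertex costs at most $\max\{1,\theta\}$. A vertex with both incoming and outgoing legs is always admissible, and it costs at most $\theta$.

\section{Abstract formula and Fourth-Moment Theorems}

\begin{theorem}[Total variation distance -- Finite Chaos Expansion]\label{thm:main}
There are constants $c,C>0$ and a nondecreasing function $\omega$ with $\omega(x)\to0$ as $x\downarrow0$, depending only on $p$ and $q$, with the following property. Let $F$ be a centered polynomial of degree at most $p$, with values in any separable Hilbert space and with $\eta=\eta_q(F)<\infty$. Let $Z$ be centered Gaussian with the same covariance. Then
\begin{enumerate}[label=(\roman*)]
\item\label{main1} $c\min\{1,\clk\}-C\eta\le\dtv(F,Z)\le C(\clk+\eta)$;
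\item\label{main2} $|\dtv(F,Z)-\Psi(\clk)|\le\omega(\eta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Restricting $Y$ to its first $d$ coordinates does not increase $\eta$. As $d\to\infty$, the corresponding values of $\clk$ and $\dtv$ increase to those of $Y$. We may thus assume that $\cle=\RR^d$. We may also assume $\eta\le1$, since otherwise the claims hold with $C$ large and $\omega=1$. Note that then $\eta\le\theta\le1$.

\smallskip
\textit{Step 1: Localization.} We view $DY$ and $-DL^{-1}Y$ as random operators from $\cle$ to $\mfh$. Fix a smooth $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/4]$ and $0$ on $[1/3,\infty)$, and define
\[
R\doteq\Id-(DY)^*(-DL^{-1}Y),\qquad\xi\doteq\tr(R^*R)^q,\qquad\chi\doteq\psi(\xi).
\]
We have $\EE R=0$ by \eqref{eq:cov}, and $\xi$ is a polynomial of degree at most $4pq$. Lemma \ref{lem:matrix} gives
\begin{equation}\label{eq:xi}
\big\|\,\|R\|_{\op}\big\|_s\le C_s\theta,\qquad\|\xi\|_2\le C\,\EE\xi\le C\eta,\qquad\EE(1-\chi)\le4\,\EE\xi\le C\eta.
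\end{equation}

Enlarge $\mfh$ so that the first chaos contains a copy of $G$ independent of $Y$. For $t\in[0,1]$, put
\[
X_t\doteq tY+\sqrt{1-t^2}\,G,\qquad u_t\doteq-DL^{-1}X_t,\qquad\Gamma_t\doteq(DX_t)^*u_t=\Id-t^2R.
\]
The family $X_t$ is isotropic, $\eta_q(X_t)\le\eta$, and its cumulants are $t^j\kappa_j$ for $j\ge3$. On $\{\xi\le1/2\}$ we have $\|R\|_{\op}\le2^{-1/(2q)}$, and hence $\|\Gamma_t^{-1}\|_{\op}\le C$.

Let $h:\RR^d\to[-1,1]$ be smooth with bounded derivatives. Below, $h$ and its derivatives are evaluated at $X_t$. By Lemma \ref{lem:IBP},
\begin{equation}\label{eq:IBP}
\big|\EE[\varphi(\xi)\la\nabla^jh,U\ra]\big|\le C_{j,n}\|U\|_2,\qquad\varphi\in\{\psi,\psi'\},
\end{equation}
for every $\cle^{\otimes j}$-valued polynomial $U$ of degree at most $n$.

\smallskip
\textit{Step 2: Cumulant expansion and the upper bound.} Define polynomials $U_j$ and $U_j'$ with values in $\cle^{\otimes j}$ by
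\[
U_1\doteq Y,\qquad U_{j+1}\doteq\la-DL^{-1}U_j,DY\ra_\mfh,\qquad U_j'\doteq\la-DL^{-1}U_j,D\xi\ra_\mfh.
\]
The cumulant formula of \cite{NouPecCum}, applied to $\la a,Y\ra$, states that $\EE\la U_j,a^{\otimes j}\ra=\kappa_j(\la a,Y\ra)/(j-1)!$ for $a\in\cle$. So the symmetrization of $\EE U_j$ is $\kappa_j/(j-1)!$, and \eqref{eq:cov} gives
\[
\EE[\chi\la\nabla^jh,U_j\ra]=\frac{\EE[\chi\la\nabla^jh,\kappa_j\ra]}{(j-1)!}+t\,\EE[\chi\la\nabla^{j+1}h,U_{j+1}\ra]+\EE[\psi'(\xi)\la\nabla^jh,U_j'\ra].
\]
For $t<1$, integration by parts in $G$ shows that the derivative of $\EE[\chi h(X_t)]$ equals $\EE[\chi\la\nabla h,Y\ra]-t\,\EE[\chi\Delta h]$. We apply the preceding identity for $j=1,\dots,m$. Since $\kappa_1=0$ and $\kappa_2=\Id$, the Laplacian cancels, and
\begin{equation}\label{eq:expansion}
\begin{split}
\frac d{dt}\EE[\chi h(X_t)]&=\sum_{j=3}^m\frac{t^{j-1}}{(j-1)!}\EE[\chi\la\nabla^jh,\kappa_j\ra]\\
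&\quad+t^m\EE[\chi\la\nabla^{m+1}h,U_{m+1}\ra]+\sum_{j=1}^mt^{j-1}\EE[\psi'(\xi)\la\nabla^jh,U_j'\ra].
\end{split}
\end{equation}

By the product formula, passing from $U_j$ to $U_{j+1}$ attaches a new vertex by at least one edge. Hence $U_j$ is a linear combination of terms $I(\mfg)$, with $\mfg$ connected on $j$ vertices and coefficients bounded in terms of $p$ and $j$. Lemma \ref{lem:diagrams}\ref{diag3} gives $\|U_{m+1}\|_2\le C\eta$.

Likewise, $U_j'$ is a combination of connected diagrams with one extra vertex, which carries a chaos kernel of $\xi$. Declare all indices and free legs outputs, and order the vertices by their distance from the extra vertex. The extra vertex costs at most $\|\xi\|_2$, and all others are admissible. So $\|U_j'\|_2\le C\eta$.

By \eqref{eq:IBP}, the second line of \eqref{eq:expansion} is $O(\eta)$, and
\begin{equation}\label{eq:derivative}
\Big|\frac d{dt}\EE[\chi h(X_t)]\Big|\le C(\clk+\eta).
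\end{equation}
Integrating over $t$ and using \eqref{eq:xi} proves the upper bound in \ref{main1}.

\smallskip
\textit{Step 3: A differential equation for the density.} Fix $3\le j\le m$. Put $K_0\doteq\kappa_j$ and $K_{n+1}\doteq X_t\diamond K_n$, where the index of $X_t$ is contracted with the first index of $K_n$. Then $K_j=\la\kappa_j,X_t^{\diamond j}\ra$, and $\|K_n\|_2\le C\|\kappa_j\|$ by Lemma \ref{lem:Wick}\ref{wick1}. Letting operators act on the first index, we write $K_n=\Gamma_tK_n+t^2RK_n$. For $n<j$, the duality between $D$ and $\delta$ gives
\begin{align*}
\EE[\chi\la\nabla^{j-n}h,K_n\ra]&=\EE[\chi\la\nabla^{j-n-1}h,\delta(u_tK_n)\ra]+t^2\,\EE[\chi\la\nabla^{j-n}h,RK_n\ra]\\
&\quad-\EE\big[\psi'(\xi)\big\la\nabla^{j-n-1}h,\la D\xi,u_tK_n\ra_\mfh\big\ra\big].
\end{align*}
The polynomials $RK_n$ and $\la D\xi,u_tK_n\ra_\mfh$ have $L^2$ norm at most $C\theta\|\kappa_j\|$, by H\"older's inequality, \eqref{eq:xi} and Lemma \ref{lem:matrix}. The same bound holds for $\delta(u_tK_n)-K_{n+1}$, by Lemma \ref{lem:Wick}\ref{wick1}. Using \eqref{eq:IBP} for these errors and iterating over $n$, we obtain
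\begin{equation}\label{eq:toWick}
\EE[\chi\la\nabla^jh,\kappa_j\ra]=\EE[\chi h(X_t)K_j]+O(\theta\|\kappa_j\|).
\end{equation}
By \eqref{eq:diagram} and Lemma \ref{lem:diagrams}\ref{diag2},
\begin{equation}\label{eq:star}
\|\kappa_j\|_*\le C\theta.
\end{equation}
Set $s_j\doteq\sum_{3\le i<j}\|\kappa_i\|$. Lemma \ref{lem:Wick}\ref{wick2}, applied to $X_t$, now gives
\begin{equation}\label{eq:toHermite}
\big\|\la\kappa_j,H_j(X_t)\ra-t^j\|\kappa_j\|^2-K_j\big\|_2\le C\theta\big(\|\kappa_j\|+s_j+s_j^j\big).
\end{equation}

Let $\gamma$ be the law of $G$. For $t<1$, let $\phi_t$ be the density with respect to $\gamma$ of the measure $A\mapsto\EE[\chi\mathbf 1_A(X_t)]$. It is a Gaussian convolution divided by the Gaussian density, so it is smooth in $(t,x)$. By \eqref{eq:derivative},
\begin{equation}\label{eq:Lipschitz}
\|\partial_t\phi_t\|_{L^1(\gamma)}\le C(\clk+\eta),\qquad\phi_0=\EE\chi=1+O(\eta).
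\end{equation}
Thus $\phi_t$ converges in $L^1(\gamma)$ as $t\uparrow1$. The limit $\phi_1$ is the density of $A\mapsto\EE[\chi\mathbf 1_A(Y)]$, and so
\begin{equation}\label{eq:TVphi}
\dtv(Y,G)=\int(1-\phi_1)_+\,d\gamma+O(\eta).
\end{equation}
Define
\[
\Lambda_t(x)\doteq\sum_{j=3}^m\frac1{j!}\Big(t^j\la\kappa_j,H_j(x)\ra-\frac{t^{2j}}2\|\kappa_j\|^2\Big),\qquad\dot\Lambda_t\doteq\partial_t\Lambda_t.
\]
Suppose that $\clk\le b$. We combine \eqref{eq:expansion}, \eqref{eq:toWick} and \eqref{eq:toHermite}, and take the supremum over compactly supported $h$. This yields
\begin{equation}\label{eq:ODE}
\|\partial_t\phi_t-\dot\Lambda_t\phi_t\|_{L^1(\gamma)}\le C_b(\theta\clk+\eta).
\end{equation}
From \eqref{eq:toHermite} and the bound on $K_j$ we also get
\begin{equation}\label{eq:L2}
\int\dot\Lambda_t^2\,(\phi_t+1)\,d\gamma\le\EE\dot\Lambda_t(X_t)^2+\EE\dot\Lambda_t(G)^2\le C_b\clk^2.
\end{equation}
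Note that $\Lambda_1=P-\clk^2/2$, where $P\doteq\sum_{j=3}^m\la\kappa_j,H_j\ra/j!$ has mean zero and variance $\clk^2$ under $\gamma$.

\smallskip
\textit{Step 4: Proof of \ref{main2}.} Let $\omega(x)$ be the supremum of $|\dtv(Y,G)-\Psi(\clk)|$ over all finite isotropic families with $\eta\le x$. We must show that this difference tends to zero along every sequence with $\eta\to0$. After passing to a subsequence, each $\|\kappa_j\|$ converges in $[0,\infty]$.

Suppose first that some limit is infinite, and let $j$ be the least such order. Then $s_j$ is bounded. Put $T\doteq\la\kappa_j,H_j\ra/\|\kappa_j\|^2$. We have $T(G)\to0$ in $L^2$, while \eqref{eq:toHermite} with $t=1$ gives $T(Y)\to1$ in $L^2$. Hence $\dtv(Y,G)\to1=\Psi(\infty)$.

Otherwise $\clk$ is bounded by some $b$ and converges to some $\sigma$. The set
\[
A_N\doteq\{x:|\la\kappa_j,H_j(x)\ra|\le N\text{ for }3\le j\le m\}
\]
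satisfies $\gamma(A_N^c)\le C_b/N^2$, and $|\Lambda_t|\le C_{b,N}$ on $A_N$ for all $t$. For each $x$ and $t<1$,
\[
e^{-\Lambda_t}\phi_t-\phi_0=\int_0^te^{-\Lambda_s}(\partial_s\phi_s-\dot\Lambda_s\phi_s)\,ds.
\]
By \eqref{eq:ODE}, it follows that $\int_{A_N}|\phi_1-e^{\Lambda_1}|\,d\gamma\le C_{b,N}\theta\to0$. The function $y\mapsto(1-y)_+$ is bounded and Lipschitz on $[0,\infty)$, and $N$ is arbitrary. So \eqref{eq:TVphi} becomes
\[
\dtv(Y,G)=\EE\big(1-e^{P(G)-\clk^2/2}\big)_++o(1).
\]
The summands of $P(G)$ are multiple integrals with kernels $\kappa_j/j!$. By \eqref{eq:star}, we have $\|\kappa_j\otimes_r\kappa_j\|\le\|\kappa_j\|_*\|\kappa_j\|\to0$ for $1\le r<j$. The theorems of Nualart--Peccati and Peccati--Tudor \cite{NuaPec,PecTud} show that $P(G)$ converges in law to $\sigma G_1$. Finally,
\[
\EE\big(1-e^{\sigma G_1-\sigma^2/2}\big)_+=\Phi(\sigma/2)-\Phi(-\sigma/2)=\Psi(\sigma).
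\]

\smallskip
\textit{Step 5: The lower bound.} Let $\clk\le1$. Integrating \eqref{eq:ODE} in $t$ gives
\[
\|\phi_1-1-\Lambda_1\|_{L^1(\gamma)}\le\int_0^1\|\dot\Lambda_t(\phi_t-1)\|_{L^1(\gamma)}\,dt+C(\theta\clk+\eta).
\]
By Cauchy--Schwarz, \eqref{eq:L2} and \eqref{eq:Lipschitz}, the integrand is at most $C\clk(\clk+\eta)^{1/2}$. With \eqref{eq:TVphi}, we obtain
\[
\dtv(Y,G)=\tfrac12\EE|P(G)|+O(\clk^{3/2}+\theta\clk+\eta).
\]
Equivalence of norms gives $\EE|P(G)|\ge c\clk$. The lower bound therefore holds when $\clk\le x_0$ and $\eta\le x_1$, for small constants $x_0,x_1>0$. Decrease $x_1$ so that $\omega(x_1)\le\Psi(x_0)/2$. If $\clk>x_0$ and $\eta\le x_1$, then \ref{main2} gives $\dtv(Y,G)\ge\Psi(x_0)/2$. If $\eta>x_1$, the bound is trivial once $C\ge c/x_1$.
\end{proof}

\begin{remark}
Total variation is much stronger than the distance $d_2$ of \cite{DukZou}, and many weak limit theorems in $\clh$ fail for it. Theorem \ref{thm:main} can then be applied to projections of $F$ of growing rank. It determines how many coordinates are jointly Gaussian, as in Section \ref{sec:BM}.
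\end{remark}

\subsection{The case of a fixed chaos}

Let $F$ lie in the $p$-th chaos, and define
\[
\varepsilon=\varepsilon(F)\doteq\max_{1\le r<p}\Big(\sum_{i_1,i_2,i_3,i_4}\la f_{i_1}\otimes_rf_{i_2},f_{i_3}\otimes_rf_{i_4}\ra^2\Big)^{1/2}.
\]
For each $r$, this is the Hilbert--Schmidt norm of the Gram matrix of the contractions. The trace of the same matrix appears in $\eta_2$. Thus $\varepsilon\le\eta_2$, and $\varepsilon$ can be far smaller: in Example \ref{ex:intro} they are of order $\sqrt d/\ell$ and $d/\ell$.

\begin{theorem}[Fourth-Moment Theorem in total variation -- Fixed Chaos]\label{thm:FMT}
Every Hilbert space-valued $F$ in the $p$-th chaos satisfies
\begin{equation}\label{eq:FMTbound}
\dtv(F,Z)\le C\big(\|\kappa_3\|+\varepsilon(F)+\eta_q(F)\big).
\end{equation}
Moreover, let $\{F_n\}$ be a sequence in the $p$-th chaos, and let $Z_n$ be Gaussian with the covariance of $F_n$. Suppose that $\eta_q(F_n)\to0$ for some $q$ and that, for some constant $b$,
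\begin{equation}\label{eq:nocancel}
\varepsilon(F_n)\le b\,(1+\|\kappa_4(F_n)\|).
\end{equation}
Then
\begin{equation}\label{eq:FMT}
\dtv(F_n,Z_n)=\Psi\Big(\sqrt{\tfrac16\|\kappa_3(F_n)\|^2+\tfrac1{24}\|\kappa_4(F_n)\|^2}\Big)+o(1).
\end{equation}
In particular, $\dtv(F_n,Z_n)\to0$ if and only if $\|\kappa_3(F_n)\|+\|\kappa_4(F_n)\|\to0$.
\end{theorem}

\begin{proof}
For \eqref{eq:FMTbound} we may assume $\varepsilon\le1$ and $\eta\le1$. Lemma \ref{lem:higher} then gives $\|\kappa_j\|\le C\varepsilon$ for $4\le j\le m$, and Theorem \ref{thm:main}\ref{main1} applies.

It suffices to prove \eqref{eq:FMT} along subsequences on which $\|\kappa_4(F_n)\|$ converges in $[0,\infty]$. If the limit is infinite, both sides tend to $1$ by Theorem \ref{thm:main}\ref{main2}. Otherwise $\varepsilon(F_n)$ is eventually bounded, and Lemma \ref{lem:higher} gives $\|\kappa_j(F_n)\|\to0$ for $5\le j\le m$. We conclude by Theorem \ref{thm:main}\ref{main2}, since $\Psi$ is Lipschitz.
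\end{proof}

\begin{remark}
\begin{enumerate}
\item Condition \eqref{eq:nocancel} is automatic when $\mfh$ is an $L^2$ space and the kernels are nonnegative. Indeed, all diagrams are then nonnegative, and the arrays defining $\varepsilon$ occur in the expansion \eqref{eq:diagram} of $\kappa_4$. This extends to the families of Remark \ref{rem:Riesz} with uniformly bounded $\Sigma^{\pm1}$. We do not know whether \eqref{eq:nocancel} can always be dropped. It is not needed for \eqref{eq:FMTbound} or for Theorem \ref{thm:main}.
\item For $\clh=\RR$ we have $\varepsilon=\eta_2\asymp\kappa_4$ and $\eta_3\le\eta_2^{3/2}$. With $q=3$, the bound \eqref{eq:FMTbound} and the lower bound of Theorem \ref{thm:main} give back \eqref{eq:NP}.
\item As a check on the constants, take the Wishart entries $Y_{ab}=n^{-1/2}\sum_{l\le n}g_{al}g_{bl}$, $1\le a<b\le N$. Here $\eta_q=nN(\frac{N-1}{2n})^q$, $\|\kappa_3\|^2/6=\binom N3/n$ and $\|\kappa_4\|^2=O(N^4/n^2)$. If $N\to\infty$ and $n/N^3\to\tau\in(0,\infty)$, then \eqref{eq:FMT} gives the limit $\Psi(1/\sqrt{6\tau})=\operatorname{Erf}(1/(4\sqrt{3\tau}))$. This is the value found in \cite{RacRic} for the full matrix.
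\end{enumerate}
\end{remark}

\subsection{The case of infinite rank}

Now let $J=\NN$ and $\eta_q(F)<\infty$, and consider the Malliavin matrix $M\doteq(\la DY_i,DY_{i'}\ra)_{i,i'}$. Its mean $\EE M=\sum_kkV_{k,k}V_{k,k}^*$ lies between $\Id$ and $p\Id$. By Lemma \ref{lem:matrix} and monotone convergence,
\begin{equation}\label{eq:M}
\EE\|M-\EE M\|_{\cls_{2q}}^{2q}<\infty.
\end{equation}
In particular, $M$ is almost surely a bounded operator on $\cle$.

\begin{theorem}[Feldman--H\'ajek Theorem -- Finite Chaos Expansion]\label{thm:FH}
Let $F$ be a centered $\clh$-valued polynomial of degree at most $p$, whose covariance has infinite rank, and suppose that $\eta_q(F)<\infty$.
\begin{enumerate}[label=(\roman*)]
\item\label{FH1} If $\clk=\infty$, then the laws of $F$ and $Z$ are mutually singular.
\item\label{FH2} If $\clk<\infty$ and $M$ is almost surely injective, then the law of $F$ is absolutely continuous with respect to the law of $Z$.
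\end{enumerate}
\end{theorem}

\begin{proof}
Write $Y_{\le n}=(Y_i)_{i\le n}$ and $Y_{>n}=(Y_i)_{i>n}$. The contraction operators of $Y_{>n}$ are those of $Y$ composed with projections that tend strongly to zero. Hence $\eta_q(Y_{>n})\to0$, and Theorem \ref{thm:main} gives
\begin{equation}\label{eq:tails}
\dtv(Y_{>n},G_{>n})=\Psi(\clk(Y_{>n}))+o(1).
\end{equation}

\textit{Proof of \ref{FH1}:} In a closed connected diagram, declare the first index an input and the others outputs. Order the vertices by their distance from the first one. All vertices are then admissible, and the resulting bound is uniform over finite truncations of $Y$. So each slice $\kappa_j(i,\cdot,\dots,\cdot)$ is square summable. By symmetry of $\kappa_j$, deleting finitely many coordinates removes a finite amount from $\clk^2$. Thus $\clk(Y_{>n})=\infty$ for all $n$, and \eqref{eq:tails} yields $\dtv(Y,G)\ge\dtv(Y_{>n},G_{>n})\to1$.

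\textit{Proof of \ref{FH2}:} Let $\mu$ and $\mu_{>n}$ be the laws of $Y$ and $Y_{>n}$. We claim that, for each $n$,
\begin{equation}\label{eq:partialAC}
\mu\ll\mathrm{Leb}_n\otimes\mu_{>n}.
\end{equation}
By \eqref{eq:M}, $M$ is a compact perturbation of an invertible operator. Being injective and nonnegative, it is almost surely bounded below by a positive multiple of $\Id$. Since $\cls_{2q}$ is separable, there are countably many balls $B(A,r)\subset\cls_{2q}$ whose union contains $M-\EE M$ almost surely, and such that $M\ge r\Id$ whenever $M-\EE M\in B(A,2r)$. Fix one of them, and put
\[
\xi\doteq\tfrac14r^{-2q}\|M-\EE M-A\|_{\cls_{2q}}^{2q}.
\]
This variable is integrable, and it is the increasing limit of its finite-dimensional truncations. It is therefore a polynomial of degree at most $4pq$.

On $\{\xi\le1/2\}$, the Malliavin matrix of every $Y_{\le d}$ is at least $r\Id$. Let $\psi$ be the cutoff from the proof of Theorem \ref{thm:main}. For $d\ge n$, Lemma \ref{lem:IBP} provides variables $N_d$, bounded in $L^2$ uniformly in $d$, such that
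\[
\EE[\psi(\xi)\,\partial_1\cdots\partial_nh(Y_{\le d})]=\EE[h(Y_{\le d})N_d].
\]
Let $N$ be a weak limit point of $\{N_d\}$. Take $a\in C_c^\infty(\RR^n)$ and a smooth cylindrical function $b$ that is bounded with bounded derivatives. Choosing $h(y)=b(y_{>n})\int\mathbf 1_{\{x\le y_{\le n}\}}a(x)\,dx$, where the inequality is coordinatewise, we get
\[
\EE[\psi(\xi)a(Y_{\le n})b(Y_{>n})]=\int_{\RR^n}a(x)\,\EE[\mathbf 1_{\{x\le Y_{\le n}\}}N\,b(Y_{>n})]\,dx.
\]
So the image of $\psi(\xi)\PP$ under $Y$ is absolutely continuous with respect to $\mathrm{Leb}_n\otimes\mu_{>n}$. The countably many events $\{\psi(\xi)=1\}$ cover $\Omega$ up to a null set, which proves \eqref{eq:partialAC}.

Now let $E\subset\RR^\NN$ be a Borel set with $\PP(G\in E)=0$. Let $E_n$ be the set of those $y_{>n}$ for which the corresponding section of $E$ has positive Lebesgue measure. Then $\PP(G_{>n}\in E_n)=0$ by Fubini's theorem, and \eqref{eq:partialAC} gives
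\[
\mu(E)\le\mu_{>n}(E_n)\le\dtv(Y_{>n},G_{>n}).
\]
Since $\clk<\infty$, we have $\clk(Y_{>n})\to0$. By \eqref{eq:tails}, $\mu(E)=0$.
\end{proof}

\begin{remark}
Injectivity of $M$ is the analogue of the Bouleau--Hirsch condition \cite{BouHir}, and it cannot be omitted. The family $(H_2(g_1)/\sqrt2,g_1,g_2,\dots)$ has finite $\eta_q$ and finite $\clk$, but its law is singular.
\end{remark}

\section{Applications}\label{sec:appl}

Section \ref{sec:BM} treats Breuer--Major processes, Section \ref{sec:Wick} treats shifts by Wick powers, and Section \ref{sec:spike} examines the assumption on contractions. Constants in this section may depend on the model.

\subsection{The resolution of the Breuer--Major theorem}\label{sec:BM}

Let $\{X_k\}_{k\in\mathbb Z}$ be a centered stationary Gaussian sequence with covariance function $\rho$. Assume that $\rho(0)=1$, that $\rho$ is nonnegative and summable, and that the spectral density is bounded away from zero. This covers the autoregressive example of \cite{DukZou} when its parameter is nonnegative. Put $T_n\doteq\sum_{k=1}^nH_p(X_k)$ and
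\[
c_j\doteq\sum_{k_2,\dots,k_j\in\mathbb Z}\kappa\big(H_p(X_0),H_p(X_{k_2}),\dots,H_p(X_{k_j})\big).
\]
Each term is a sum over connected diagrams of products of values of $\rho$, so it is nonnegative. Keeping only the edges of a spanning tree shows that $c_j<\infty$. Let $\nu\doteq3$ if $p$ is even and $\nu\doteq4$ if $p$ is odd. Then $\kappa_\nu(H_p(X_0))>0$, and for odd $p$ all cumulants of odd order vanish.

\begin{proposition}\label{prop:BM}
Compare each family below with the centered Gaussian family of the same covariance.
\begin{enumerate}[label=(\roman*)]
\item\label{BM1} If $\ell\to\infty$ and $d\ell^{2-\nu}\to\tau\in[0,\infty]$, then the total variation distance for $(T_\ell,T_{2\ell},\dots,T_{d\ell})$ converges to $\Psi\big(c_\nu\sqrt{\tau/(\nu!\,c_2^\nu)}\big)$.
\item\label{BM2} Let $0=n_0<n_1<\cdots$ have gaps $\ell_i=n_i-n_{i-1}$ with $\sum_i\ell_i^{-s}<\infty$ for some $s>0$. The law of $(T_{n_i})_{i\ge1}$ is absolutely continuous if $\sum_i\ell_i^{2-\nu}<\infty$, and singular otherwise.
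\end{enumerate}
\end{proposition}

Thus a path of length $n$ can be observed at $o(n^{1/2})$ equally spaced times if $p$ is even, and at $o(n^{2/3})$ times if $p$ is odd, before it can be told from a Gaussian path. For $n_i=\lfloor i^\alpha\rfloor$ with $\alpha>1$, absolute continuity holds exactly when $\alpha>2$ and $\alpha>3/2$, respectively.

\begin{proof}
Let $B_i$ be the $i$-th block of times, of length $\ell_i$, and put $S_i\doteq\ell_i^{-1/2}\sum_{k\in B_i}H_p(X_k)$. Write $X_k=I_1(h_k)$. By the Schur product theorem, for each $r\ge1$ the Gram matrix $(\rho(k-k')^r)$ of the vectors $h_k^{\otimes r}$ is bounded and invertible. So Remark \ref{rem:Riesz} applies to $S$.

Up to a constant, the operator $V_{p,r}$ of $S$ is the composition of three maps. The first is $u\mapsto(\la u,h_k^{\otimes r}\ra)_k$. The second multiplies the coordinates in $B_i$ by $\ell_i^{-1/2}$. The third is $x\mapsto(\sum_{k\in B_i}x_kh_k^{\otimes(p-r)})_i$. The first and third are bounded, so
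\begin{equation}\label{eq:BMeta}
\eta_q\le C\sum_i\ell_i^{1-q}.
\end{equation}
Next, $\kappa(S_{i_1},\dots,S_{i_j})=(\ell_{i_1}\cdots\ell_{i_j})^{-1/2}A(i_1,\dots,i_j)$, where $A$ is symmetric and nonnegative, and
\begin{equation}\label{eq:BMA}
\ell_i\,\kappa_j(H_p(X_0))\le A(i,\dots,i)\le\sum_{i_2,\dots,i_j}A(i,i_2,\dots,i_j)\le c_j\ell_i.
\end{equation}

\textit{Proof of \ref{BM1}:} By dominated convergence, $A(i,\dots,i)/\ell\to c_j$. For $j=2$, this and \eqref{eq:BMA} show that $\|\Sigma-c_2\Id\|_{\op}\to0$. For general $j$, they show that the isotropic family satisfies
\[
\|\kappa_j\|^2=(c_j^2c_2^{-j}+o(1))\,d\ell^{2-j}.
\]
If $\tau<\infty$, only the order $j=\nu$ contributes in the limit, and $\eta_4\to0$ by \eqref{eq:BMeta}. Theorem \ref{thm:main}\ref{main2} gives the claim. The case $\tau=\infty$ follows by discarding blocks.

\textit{Proof of \ref{BM2}:} By \eqref{eq:BMeta}, $\eta_q<\infty$ for large $q$. In the sum defining $\|\kappa_j\|^2$ we may assume, at the cost of a factor $j$, that the first block is a shortest one. Then \eqref{eq:BMA} gives $\|\kappa_j\|^2\le C\sum_i\ell_i^{2-j}$, with a matching lower bound for $j=\nu$. Hence $\clk<\infty$ exactly when $\sum_i\ell_i^{2-\nu}<\infty$. Finally, the Malliavin matrix of $S$ dominates a positive multiple of the diagonal matrix with entries $\ell_i^{-1}\sum_{k\in B_i}H_{p-1}(X_k)^2$. It is thus almost surely injective, and Theorem \ref{thm:FH} applies.
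\end{proof}

\subsection{Nonlinear shifts beyond the Cameron--Martin space}\label{sec:Wick}

Let $Q$ be the Fourier multiplier on the circle with symbol $a_k=(1+|k|)^{-\beta}$, where $2/3<\beta\le3/4$. Let $X$ and $X'$ be independent centered Gaussian distributions with covariance $Q$. The convolution estimates
\[
(a*a)_k\asymp(1+|k|)^{1-2\beta},\qquad(a*a*a)_k\asymp(1+|k|)^{2-3\beta}
\]
show that the Wick cube $X^{\diamond3}$ exists. They also show that the Cameron--Martin norm of $QX^{\diamond3}$ has infinite second moment. Shifts of this form are the first perturbative correction in a fractional $\Phi^4$ model; see \cite{HKN} for singularity results on the full equations.

\begin{proposition}
Let $\lambda\ne0$. With respect to the law of $X$, the law of $X+\lambda QX^{\diamond3}$ is singular, and the law of $X+\lambda Q(X')^{\diamond3}$ is absolutely continuous.
\end{proposition}

\begin{proof}
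Apply $Q^{-1/2}$ to either field, and let $S$ be the family of real Fourier coefficients. It is the sum of a white noise and a third-order term. The kernel of the latter is a multiple of the symmetric four-tensor $w$ whose complex Fourier coefficients are
\[
w(k_1,\dots,k_4)=(a_{k_1}a_{k_2}a_{k_3}a_{k_4})^{1/2}\,\mathbf 1_{\{k_1+\dots+k_4=0\}}.
\]
The flattenings of $w$ with one and two inputs have singular values $(a_k(a*a*a)_k)^{1/2}$ and $(a*a)_k$, respectively. Both are of order $(1+|k|)^{1-2\beta}$, so they lie in $\ell^4$ but not in $\ell^2$. Each nonzero operator $V_{k,r}$ or $W_{k,r}$ with $r<k$ is a multiple of one of these flattenings. Hence $\eta_2<\infty$, while $\|w\|=\infty$.

The covariance of $S$ is the identity plus a nonnegative Hilbert--Schmidt operator. So Remark \ref{rem:Riesz} applies, and the Gaussian law with this covariance is equivalent to white noise.

Consider a closed connected diagram with at least three vertices. Suppose that two vertices of order three are adjacent. They share $r\le2$ edges, and their contraction has norm $\|V_{3,r}\|_{\cls_4}^2<\infty$. Ordering the other vertices by their distance from this pair shows that the diagram is square summable. The only remaining diagrams consist of one vertex of order three joined to three vertices of order one. These contribute $24\lambda w$ to the fourth cumulant of $S$ for the first field, and zero for the second.

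Thus $\clk=\infty$ in the first case and $\clk<\infty$ in the second. In the second case the Malliavin matrix of $S$ dominates the identity. We conclude by Theorem \ref{thm:FH}.
\end{proof}

\subsection{Spiked tensors and the role of the contractions}\label{sec:spike}

Let $p\ge3$ and $0<\lambda<1$. Following the spiked tensor model of \cite{MonRic}, put
\[
Y\doteq\sqrt{1-\lambda^2}\,G'+\lambda\,g^{(1)}\otimes\dots\otimes g^{(p)}\in(\RR^n)^{\otimes p},
\]
where all entries of $G',g^{(1)},\dots,g^{(p)}$ are independent and standard normal. For $r<p$, we have $W_{p,r}=0$, and $V_{p,r}^*V_{p,r}$ has trace $\lambda^2n^p$ and norm $\lambda^2n^{p-r}/\binom pr$. Hence $\eta_q\le n(\lambda^2n^{p-1})^q$. Formula \eqref{eq:formula} therefore holds whenever $\lambda^2\le n^{1-p-\alpha}$ for some $\alpha>0$.

Now take $\lambda^2=b^2n^{1-p}$, with $b$ a large constant. A joint cumulant of order $j\ge3$ vanishes unless every variable $g^{(s)}_a$ occurs in it an even number of times. Consequently,
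\[
\|\kappa_j\|^2\le C_j\lambda^{2j}n^{pj/2}\to0\qquad\text{for every }j\ge3.
\]
On the other hand, the injective norm of a standard Gaussian tensor is at most $C_p\sqrt n$ with probability tending to one. The injective norm of the spike is $(b+o(1))\sqrt n$ in probability. So $\dtv(Y,G)\to1$ if $b>2C_p$.

Thus \eqref{eq:formula} can fail for every choice of $m$ if nothing is assumed about contractions. In this model our assumption holds up to a factor $n^{\alpha}$ from a point of failure. We do not claim that it is necessary in general, and we do not know whether smallness in operator norm would suffice.

\section{Auxiliary Lemmas}

In this section $Y$ is an isotropic family. It is finite, except possibly in Lemma \ref{lem:higher}.

\begin{lemma}\label{lem:diagrams}
Let $\theta\le1$, and let $\mfg$ be a connected diagram with $j$ vertices.
\begin{enumerate}[label=(\roman*)]
\item\label{diag1} If $\mfg$ is not closed, the flattening of $t_\mfg$ from the free legs to the indices has operator norm at most $1$, and at most $\theta$ if $j\ge2$.
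\item\label{diag2} If $\mfg$ is closed and $j\ge3$, then $\|t_\mfg\|_*\le\theta$.
\item\label{diag3} If $j>m$, then $\|t_\mfg\|\le C\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Proof of \ref{diag1}:} Start at a vertex with a free leg, and order the vertices by their distance from it. Every vertex has an incoming leg, so all are admissible. If $j\ge2$, the first vertex also has an outgoing leg.

\textit{Proof of \ref{diag2}:} Let $A$ and $B$ be the nonempty sets of vertices whose indices are inputs and outputs. List $A$ by decreasing distance from $B$, and then $B$ by increasing distance from $A$. Each vertex of $A$ has a later neighbor, and each vertex of $B$ has an earlier one. So all vertices are admissible. If an edge lies within $A$ or within $B$, one of its endpoints has both incoming and outgoing legs, and we are done.

Otherwise all edges join $A$ to $B$. Suppose that there are adjacent vertices $a\in A$ and $b\in B$ that each have another neighbor. In the order $A\setminus\{a\},\,b,\,a,\,B\setminus\{b\}$, all vertices are admissible, and $a$ and $b$ cost at most $\theta$.

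If there is no such pair, the graph is a star with at least two leaves. After taking adjoints, we may assume that its center lies in $A$. The center contracted with one leaf is an operator $W_{k,r}$ with $r<k$, which costs at most $\theta$. Each further leaf costs at most $1$.

\textit{Proof of \ref{diag3}:} Each vertex has at most $p$ neighbors. A ball of radius $2q$ thus has at most $1+p+\dots+p^{2q}<m$ vertices, and so $\mfg$ contains a geodesic $v_0,\dots,v_{2q+1}$. Nonconsecutive vertices of a geodesic are not adjacent. Let $t$ be the tensor obtained by contracting $v_1,\dots,v_{2q}$ along the edges between them.

View $v_a$ as a family of operators $B_{a,\alpha}$, from its legs joined to $v_{a-1}$ to its legs joined to $v_{a+1}$. Here $\alpha$ runs through an orthonormal basis for the index and the remaining legs of $v_a$. Both $\sum_\alpha B_{a,\alpha}^*B_{a,\alpha}$ and $\sum_\alpha B_{a,\alpha}B_{a,\alpha}^*$ have the form $V_{k,r}^*V_{k,r}$ with $1\le r<k$. Put $B_a\doteq\sum_\alpha g_{a,\alpha}B_{a,\alpha}$, with independent standard normal coefficients. By H\"older's inequality for Schatten norms, independence and \eqref{eq:NCK},
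\[
\|t\|^2=\EE\|B_{2q}\cdots B_1\|_{\cls_2}^2\le\prod_{a=1}^{2q}\EE\|B_a\|_{\cls_{2q}}^2\le C\theta^{4q}=C\eta^2.
\]
Now treat $t$ as a single vertex, and declare all indices and free legs of $\mfg$ outputs. Order the other vertices by their distance from $t$. They are all admissible, so $\|t_\mfg\|\le\|t\|$.
\end{proof}

For a random operator $B:E\to E'$, we regard $D^aB$ as a random operator from $E$ to $\mfh^{\otimes a}\otimes E'$. For $a\ge1$, we regard $D^aY^k$ as a random operator from $\cle$ to $\mfh^{\otimes a}$.

\begin{lemma}\label{lem:matrix}
Put $\bar\theta\doteq\max\{1,\theta\}$ and $M_{k,l}\doteq(DY^k)^*DY^l$. For $a\ge0$ and $2q\le s<\infty$,
\[
\big(\EE\|D^a(M_{k,l}-\EE M_{k,l})\|_{\cls_s}^s\big)^{1/s}\le C_{a,s}\theta\bar\theta,\qquad\big(\EE\|D^{a+1}Y^k\|_{\op}^s\big)^{1/s}\le C_{a,s}\bar\theta.
\]
\end{lemma}

\begin{proof}
Let $\mfg$ be a connected diagram with two vertices $v,v'$ and at least one free leg. Let $T$ be a flattening of $t_\mfg$ in which the index of $v$ is an output and that of $v'$ is an input. We claim that
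\begin{equation}\label{eq:two}
\|T\|_{\cls_{2q}}\le\theta\bar\theta.
\end{equation}

Suppose first that some free leg of $v$ is an output. In the order $v',v$, the vertex $v'$ is admissible, and $T_v=V_{k,r}$ for some $1\le r<k$. Replace $T_v$ by an arbitrary Hilbert--Schmidt operator $B$ between the same spaces, and call the result $T(B)$. The ordering bound gives $\|T(B)\|_{\op}\le\bar\theta\|B\|_{\op}$. The Hilbert--Schmidt norm does not depend on the flattening, so we can estimate it in the order $v,v'$ with no inputs. This gives $\|T(B)\|_{\cls_2}\le\bar\theta\|B\|_{\cls_2}$. Both bounds hold for complex $B$ as well. Interpolating the linear map $B\mapsto T(B)$ between Schatten classes proves \eqref{eq:two}. If some free leg of $v'$ is an input, we apply this argument to $T^*$.

In the remaining case, all free legs of $v$ are inputs and all free legs of $v'$ are outputs. If both vertices have free legs, use the order $v,v'$. Again $v'$ is admissible and $T_v=V_{k,r}$ with $1\le r<k$, so the same interpolation applies. If one vertex has no free leg, then $T$ or $T^*$ is an operator $W_{k,r}$ with $r<k$. This completes the proof of \eqref{eq:two}.

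Next, $D^aI(\mfg)$ is a sum of boundedly many operator-valued integrals $I_n(t_\mfg)$, in which $a$ free legs are outputs and the other $n$ are integrated. For $n=0$ we use \eqref{eq:two} directly. For $n\ge1$, realize the isonormal process as $\mathsf W=n^{-1/2}(\mathsf W_1+\dots+\mathsf W_n)$, with independent copies $\mathsf W_i$. Then
\[
I_n(t_\mfg)=n^{n/2}\,\EE\big[(\mathsf W_1\otimes\dots\otimes\mathsf W_n)(t_\mfg)\,\big|\,\mathsf W\big].
\]
Apply Jensen's inequality, and then \eqref{eq:NCK} conditionally to each $\mathsf W_i$ in turn. Each application turns one leg into an input or an output. By \eqref{eq:two}, and since $s\ge2q$,
\[
\big(\EE\|D^aI(\mfg)\|_{\cls_s}^s\big)^{1/s}\le C_{a,s}\theta\bar\theta.
\]
By the product formula, $M_{k,l}-\EE M_{k,l}$ is a linear combination of such terms $I(\mfg)$, which proves the first bound. The matrix $(D^{a+1}Y^k)^*D^{a+1}Y^k$ is a combination of the same kind plus a multiple of $V_{k,k}V_{k,k}^*$. This proves the second bound.
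\end{proof}

\begin{lemma}\label{lem:IBP}
Let $u$ be either $DY$ or $-DL^{-1}Y$, and put $\Gamma\doteq(DY)^*u$. Let $\xi\ge0$ be a polynomial of degree at most $4pq$. Suppose that $\theta\le b$, that $\EE\xi\le b$, and that $\|\Gamma^{-1}\|_{\op}\le b$ on $\{\xi\le1/2\}$. Let $\varphi$ be smooth on $[0,\infty)$ and vanish on $[1/3,\infty)$.

Then, for every $\cle^{\otimes j}$-valued polynomial $U$ of degree at most $n$, there is a random variable $N$ such that
\[
\EE[\varphi(\xi)\la\nabla^jh(Y),U\ra]=\EE[h(Y)N],\qquad\|N\|_2\le C_{j,n,b,\varphi}\|U\|_2,
\]
for all bounded smooth $h$ with bounded derivatives.
\end{lemma}

\begin{proof}
Choose a smooth $\tilde\psi$ that equals $1$ on $[0,1/3]$ and $0$ on $[1/2,\infty)$. Put $B\doteq\tilde\psi(\xi)\,u\,\Gamma^{-1}$, a random operator from $\cle$ to $\mfh$. It is Malliavin smooth, because inversion agrees near $\{\|\Gamma^{-1}\|_{\op}\le b\}$ with a smooth function having bounded derivatives.

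By Lemma \ref{lem:matrix}, all moments of $\|D^au\|_{\op}$ and $\|D^a\Gamma\|_{\op}$ are bounded independently of the dimension. The same holds for the derivatives of $\tilde\psi(\xi)$ and $\varphi(\xi)$, by equivalence of norms. Differentiating $\Gamma\Gamma^{-1}=\Id$ shows that, on $\{\xi\le1/2\}$ and for $a\ge1$,
\[
\|D^a(\Gamma^{-1})\|_{\op}\le b\sum_{i=1}^a\binom ai\|D^i\Gamma\|_{\op}\|D^{a-i}(\Gamma^{-1})\|_{\op}.
\]
Here we used that tensoring with an identity preserves operator norms. By the Leibniz rule, $\EE\|D^aB\|_{\op}^s\le C_{a,s,b}$. H\"older's inequality and \eqref{eq:Meyer} then give
\begin{equation}\label{eq:step}
\|\delta(BA)\|_{a,s}\le C_{a,s,b}\|A\|_{a+1,2s}
\end{equation}
for every Malliavin smooth tensor $A$, where $B$ acts on the first index.

Suppose that $A$ takes values in $\cle^{\otimes j}$ and vanishes on $\{\xi>1/3\}$. Then $(DY)^*BA=A$, and so
\[
\EE\la\nabla^jh(Y),A\ra=\EE\big\la D[\nabla^{j-1}h(Y)],BA\big\ra=\EE\la\nabla^{j-1}h(Y),\delta(BA)\ra.
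\]
By locality, $\delta(BA)$ also vanishes on $\{\xi>1/3\}$. We start from $A=\varphi(\xi)U$ and iterate $j$ times. By \eqref{eq:step}, the resulting variable $N$ has $L^2$ norm at most a constant times $\|\varphi(\xi)U\|_{j,2^{j+1}}$. This is at most $C_{j,n,b,\varphi}\|U\|_2$.
\end{proof}

\begin{lemma}\label{lem:Wick}
Let $\theta\le1$ and $u=-DL^{-1}Y$.
\begin{enumerate}[label=(\roman*)]
\item\label{wick1} Let $U=(U_i)_{i\in J}$ be a tensor-valued polynomial of degree at most $n$, and put $Y\diamond U\doteq\sum_iY_i\diamond U_i$. Then
\[
\|Y\diamond U\|_2\le C_n\|U\|_2,\qquad\|\delta(uU)-Y\diamond U\|_2\le C_n\theta\|U\|_2.
\]
\item\label{wick2} Let $3\le j\le m$, $K\in\cle^{\otimes j}$ and $s_j=\sum_{3\le i<j}\|\kappa_i\|$. Then
\[
\|\la K,H_j(Y)-Y^{\diamond j}-\kappa_j\ra\|_2\le C\theta\|K\|+C\|K\|_*(s_j+s_j^j).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Proof of \ref{wick1}:} We have $uU=\sum_k(k!)^{-1/2}\sum_iI_{k-1}(f_{k,i})U_i$. Expand the products. The divergence then turns the remaining leg of $f_{k,i}$ into an integration variable. In each resulting term, a vertex of order $k$ is attached to a chaos kernel of $U$ through its index and $r$ of its legs, where $0\le r\le k-1$. This applies $V_{k,k-r}^*$ to the kernel. The terms with $r=0$ add up to $Y\diamond U$ and cost at most $1$. The others cost at most $\theta$.

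\textit{Proof of \ref{wick2}:} For $A\subset\{1,\dots,j\}$, let $O_A$ be the sum of $I(\mfg)$ over the diagrams on $A$ with no closed component. Separating the closed components in \eqref{eq:diagram} gives $Y^{\otimes j}=\sum_AO_A\otimes\EE Y^{\otimes A^c}$. By the definition of $H_j$, with $G$ independent of $Y$,
\[
H_j(Y)=\sum_AO_A\otimes\EE(Y+\mathrm iG)^{\otimes A^c}=\sum_A\sum_\pi O_A\otimes\bigotimes_{B\in\pi}\kappa_{|B|}.
\]
Here $\pi$ runs over the partitions of $A^c$ into blocks of size at least three, because the first two cumulants of $Y+\mathrm iG$ vanish.

Lemma \ref{lem:diagrams}\ref{diag1}, applied to each component, gives $\|\la K',O_A\ra\|_2\le C\|K'\|$ for every tensor $K'$. A diagram with at least one edge gains a factor $\theta$, and the diagrams without edges add up to the Wick power. So the term $A=\{1,\dots,j\}$ contributes $\la K,Y^{\diamond j}\ra$, up to an error $C\theta\|K\|$. The term with $A=\emptyset$ and a single block is $\la K,\kappa_j\ra$. Every other term has a block $B$ with $3\le|B|<j$. Contracting $K$ with $\kappa_{|B|}$ gives a tensor of norm at most $\|K\|_*s_j$, and each further block costs at most $s_j$.
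\end{proof}

\begin{lemma}\label{lem:higher}
Let $F$ lie in the $p$-th chaos. Then $\|\kappa_4\|\le C\varepsilon$, and $\|\kappa_j\|\le C_j\theta\,\varepsilon^{(j-1)/4}$ for $j\ge5$.
\end{lemma}

\begin{proof}
By truncation we may assume that $J$ is finite. Regard $w\doteq\sum_if_i\otimes f_i$ as a symmetric $p$-tensor over $\mfh\otimes\mfh$. For $1\le r<p$,
\[
\|w\otimes_rw\|^2=\sum_{i_1,i_2,i_3,i_4}\la f_{i_1}\otimes_rf_{i_2},f_{i_3}\otimes_rf_{i_4}\ra^2\le\varepsilon^2.
\]
It follows that $\|w\|_*\le\varepsilon^{1/2}$. The flattening of $w$ with $r$ inputs is also a composition of $V_{p,r}\otimes\Id$ and $\Id\otimes V_{p,p-r}^*$, so $\|w\|_*\le\theta^2$.

Let $\mfg$ be closed and connected, with $j\ge4$ vertices. Then $\|t_\mfg\|^2$ is the number obtained by placing $w$ at every vertex and contracting along the edges. Two vertices share at most $p-1$ edges, so each vertex has at least two neighbors. Choose a maximal collection of disjoint pairs of adjacent vertices, and let $n$ be the number of pairs. All neighbors of an unpaired vertex are paired.

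If the neighbors of an unpaired vertex $v$ form a single pair $\{a,b\}$, we group the three vertices together. A pair receives at most one such vertex, since at most $2p-2$ edges leave it. A pair, once contracted, has norm at most $\varepsilon$. In a triple, one of $a,b$, say $b$, has a neighbor outside the triple, because $j\ge4$. Contracting $v$ with $a$ first and then applying $b$ shows that the triple has norm at most $\varepsilon\|w\|_*$.

Order the groups arbitrarily. Each remaining vertex is adjacent to at least two groups, and we insert it directly after the first of them. It then has both incoming and outgoing edges. The ordering bound gives
\begin{equation}\label{eq:matching}
\|t_\mfg\|^2\le\varepsilon^n\|w\|_*^{j-2n}.
\end{equation}
For $j=4$ this is at most $\varepsilon^2$. If $j>2n$, it is at most $\theta^2\varepsilon^{(j-1)/2}$.

It remains to treat $j=2n\ge6$. By connectedness, some pair $\{a,b\}$ is adjacent to at least two other pairs. Both $a$ and $b$ have neighbors outside their pair. We can therefore find distinct pairs $P,P'$ adjacent to $a$ and $b$, respectively. Treat $a$ and $b$ as single vertices, and use an order that begins with $P,a,b,P'$. This proves \eqref{eq:matching} with $n-1$ in place of $n$, and the same bound follows. We conclude by summing over $\mfg$ in \eqref{eq:diagram}.
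\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{BalCar} V. Bally and L. Caramellino. On the distances between probability density functions. \emph{Electron. J. Probab.} 19 (2014).

\bibitem{BLNH} A. S. Bandeira, K. Lucca, P. Nizi\'c-Nikolac and R. van Handel. Matrix chaos inequalities and chaos of combinatorial type. In \emph{Proc. 57th ACM Symposium on Theory of Computing} (2025).

\bibitem{Bar} A. D. Barbour. Asymptotic expansions based on smooth functions in the central limit theorem. \emph{Probab. Theory Related Fields} 72 (1986), 289--303.

\bibitem{BBCP} F. Bassetti, S. Bourguin, S. Campese and G. Peccati. \emph{Statist. Probab. Lett.} 233 (2026), 110671.

\bibitem{BBNP} H. Bierm\'e, A. Bonami, I. Nourdin and G. Peccati. Optimal Berry--Esseen rates on the Wiener space: the barrier of third and fourth cumulants. \emph{ALEA} 9 (2012), 473--500.

\bibitem{BouHir} N. Bouleau and F. Hirsch. \emph{Dirichlet Forms and Analysis on Wiener Space}. De Gruyter, 1991.

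\bibitem{BouCam} S. Bourguin and S. Campese. Approximation of Hilbert-valued Gaussians on Dirichlet structures. \emph{Electron. J. Probab.} 25 (2020), 1--30.

\bibitem{BBH} M. Brennan, G. Bresler and B. Huang. De Finetti-style results for Wishart matrices: combinatorial structure and phase transitions. arXiv:2103.14011.

\bibitem{BDER} S. Bubeck, J. Ding, R. Eldan and M. Z. R\'acz. Testing for high-dimensional geometry in random graphs. \emph{Random Structures Algorithms} 49 (2016), 503--532.

\bibitem{CCL} H. Chen, Y. Chen and Y. Liu. Optimal Sobolev rate for Gaussian density approximation of Wiener chaos vectors. arXiv:2609.07066.

\bibitem{DeKun} D. De and D. Kunisky. Statistical-to-computational gaps in central limit theorems for high-dimensional tensors. arXiv:2611.15803.

\bibitem{DukZou} M.-C. D\"uker and P. Zoubouloglou. The Fourth-Moment Theorem on Hilbert spaces. arXiv:2509.20342.

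\bibitem{Fel} J. Feldman. Equivalence and perpendicularity of Gaussian processes. \emph{Pacific J. Math.} 8 (1958), 699--708.

\bibitem{HaaPis} U. Haagerup and G. Pisier. Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.} 71 (1993), 889--925.

\bibitem{HKN} M. Hairer, S. Kusuoka and H. Nagoji. Singularity of solutions to singular SPDEs. Preprint, 2024.

\bibitem{Haj} J. H\'ajek. On a property of normal distributions of any stochastic process. \emph{Czechoslovak Math. J.} 8 (1958), 610--618.

\bibitem{HKKLMT} J.-T. Hsieh, D. M. Kane, P. K. Kothari, J. Li, S. Mohanty and S. Tiegel. Rigorous implications of the low-degree heuristic. arXiv:2601.05850.

\bibitem{Jan} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{JiaLi} T. Jiang and D. Li. Approximation of rectangular beta-Laguerre ensembles and large deviations. \emph{J. Theoret. Probab.} 28 (2015), 804--847.

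\bibitem{Kak} S. Kakutani. On equivalence of infinite product measures. \emph{Ann. of Math.} 49 (1948), 214--224.

\bibitem{LNP} M. Ledoux, I. Nourdin and G. Peccati. Stein's method, logarithmic Sobolev and transport inequalities. \emph{Geom. Funct. Anal.} 25 (2015), 256--306.

\bibitem{LusPis} F. Lust-Piquard and G. Pisier. Non commutative Khintchine and Paley inequalities. \emph{Ark. Mat.} 29 (1991), 241--260.

\bibitem{Man} P. Mansanarez. Edgeworth expansion on sums of Wiener chaos. arXiv:2611.19528.

\bibitem{MPS} P. Mansanarez, G. Poly and Y. Swan. Edgeworth expansion on Wiener chaos. arXiv:2510.14002.

\bibitem{MinSpe} J. A. Mingo and R. Speicher. Sharp bounds for sums associated to graphs of matrices. \emph{J. Funct. Anal.} 262 (2012), 2272--2288.

\bibitem{MonRic} A. Montanari and E. Richard. A statistical model for tensor PCA. In \emph{Advances in Neural Information Processing Systems} 27 (2014).

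\bibitem{NouPecCum} I. Nourdin and G. Peccati. Cumulants on the Wiener space. \emph{J. Funct. Anal.} 258 (2010), 3775--3791.

\bibitem{NouPecBook} I. Nourdin and G. Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.

\bibitem{NouPecOpt} I. Nourdin and G. Peccati. The optimal fourth moment theorem. \emph{Proc. Amer. Math. Soc.} 143 (2015), 3123--3133.

\bibitem{NPS} I. Nourdin, G. Peccati and Y. Swan. Entropy and the fourth moment phenomenon. \emph{J. Funct. Anal.} 266 (2014), 3170--3207.

\bibitem{NouRos} I. Nourdin and J. Rosi\'nski. Asymptotic independence of multiple Wiener--It\^o integrals and the resulting limit laws. \emph{Ann. Probab.} 42 (2014), 497--526.

\bibitem{Nua} D. Nualart. \emph{The Malliavin Calculus and Related Topics}, 2nd ed. Springer, 2006.

\bibitem{NuaPec} D. Nualart and G. Peccati. Central limit theorems for sequences of multiple stochastic integrals. \emph{Ann. Probab.} 33 (2005), 177--193.

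\bibitem{PecTud} G. Peccati and C. A. Tudor. Gaussian limits for vector-valued multiple stochastic integrals. In \emph{S\'eminaire de Probabilit\'es XXXVIII}, Springer, 2005, 247--262.

\bibitem{RacRic} M. Z. R\'acz and J. Richey. A smooth transition from Wishart to GOE. \emph{J. Theoret. Probab.} 32 (2019), 898--906.

\bibitem{Ram} R. Ramer. On nonlinear transformations of Gaussian measures. \emph{J. Funct. Anal.} 15 (1974), 166--187.

\end{thebibliography}
\end{document}
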